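\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\numberwithin{equation}{section}

\title[Recovery by finitely many incident waves]{Recovering smooth refractive indices and metrics by finitely many incident waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the formally determined problem of recovering a smooth refractive index, or a Riemannian metric, in $\R^n$, $n\ge2$. The data are the far-field patterns of finitely many plane waves or point sources over an interval of frequencies. We prove global uniqueness under a geometric condition on only one of the two media: the first arrivals of the waves must reach each point from all sides. No smallness, convex foliation or auxiliary solution is needed. In particular, every simple metric is determined by finitely many point sources. Every smooth contrast $V$ supported in a ball $\Omega$ with $\diam(\Omega)\norm{\nabla\log(1+V)}_\infty<2$ is determined by finitely many plane waves, even when caustics are present.
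\end{abstract}

\maketitle

\section{Introduction}

\subsection{Mathematical setup}
Let $n\ge2$. By a \emph{medium} we mean an operator $L$ on $\R^n$ of one of two types.
\begin{enumerate}
\item[(I)] $L=(1+V)^{-1}\Delta$, where $V\in C_c^\infty(\R^n)$ is real and the refractive index $1+V$ is positive. The associated metric is $g=(1+V)\,dx^2$.
\item[(II)] $L=\Delta_g$, where $g$ is a smooth Riemannian metric that is Euclidean outside a compact set.
\end{enumerate}
A \emph{source} is a direction $d\in\mathbb S^{n-1}$ or a point $q\in\R^n$. At the wave number $k>0$ it generates the total field $u=u(x,k)$ given, respectively, by
\[
(L+k^2)u=0,\quad u=e^{ikx\cdot d}+u^s,\qquad\text{or}\qquad (L+k^2)u=-\delta_q,\quad u=u^s,
\]
where $u^s$ satisfies the Sommerfeld radiation condition. The far-field pattern $A$ is defined by
\[
u^s(r\hat x,k)=\frac{e^{ikr}}{r^{(n-1)/2}}\big(A(\hat x,k)+O(r^{-1})\big),\qquad r\to\infty .
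\]

Throughout, $\Omega$ is an open ball outside which the medium is known, and point sources lie outside $\overline\Omega$. We fix finitely many sources, indexed by $j$, and a nonempty open interval $I\subset(0,\infty)$. The question is whether the functions
\begin{equation}\label{data}
A_j(\hat x,k),\qquad \hat x\in\mathbb S^{n-1},\quad k\in I,
\end{equation}
determine the medium in $\Omega$. The data and the unknown both depend on $n$ variables. Objects belonging to a second medium will carry a prime.

\subsection{Connection to existing studies and discussions}
When all incident directions are available, a refractive index is determined at one frequency \cite{SyU,Buk}. A metric is determined when all sources and frequencies are available \cite{BeKu}. Bl{\aa}sten and Liu \cite{BL} went to the other extreme. They showed that one far-field pattern at one frequency determines a piecewise constant index with a known polyhedral cell structure or a nested polyhedral structure, if the total field is nonzero at the vertices. They conjectured that one or a few plane waves distinguish much more general media, such as piecewise polynomial ones. For finite-dimensional classes and random measurements, see \cite{APSS}.

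A single frequency leaves little room for such generality. For example, let $s(x)=\prod_{a=1}^n(1-x_a^2)_+^2$ and
\[
V=-k^{-2}\big(\Delta s+|\nabla s|^2+2ik\,d\cdot\nabla s\big).
\]
Then $e^{ikx\cdot d+s}$ solves $(\Delta+k^2(1+V))u=0$ and equals the incident wave outside a cube. So this complex polynomial on a cube is invisible at the given $k$ and $d$. (Designing a medium with gain and loss from a prescribed field is familiar in optics \cite{MMCR}.) We therefore keep the number of incident waves finite and let the frequency vary.

For a Schr\"odinger potential, the corresponding problem was solved for generic potentials by Stefanov \cite{St}. Rakesh and Salo \cite{RS} solved it for all smooth compactly supported potentials, using two opposite plane waves. Ma and Salo \cite{MS} allowed a known background metric under symmetry and convexity assumptions.

A refractive index is harder to recover, because the wave fronts depend on the unknown. Perturbative results for indices close to a constant are in \cite{Rom,MPS}. Oksanen, Rakesh and Salo \cite{ORS1} proved that finitely many plane waves distinguish the Euclidean metric from all others. The closest work to ours is their subsequent paper \cite{ORS2}, which compares two general media. It assumes the absence of caustics and a pseudoconvexity condition. Besides the plane waves, its data include certain complementary solutions. Other single-measurement theorems use a nondegenerate initial state inside the medium \cite{BK,SU}, or a source that encodes infinitely many point sources \cite{HLO}.

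Our theorems use only the data \eqref{data}. They need no pseudoconvex function, they allow caustics, and they put no geometric restriction on the second medium. To our knowledge, global uniqueness for large smooth indices or metrics from finitely many plane waves or point sources alone was not known. We do not treat a single plane wave. Our geometric condition is also a real restriction: it fails, for instance, in a narrow channel that every first arrival crosses in the same direction.

\subsection{Improvements to the method}
The main step is a local unique continuation theorem for the coefficients, across an arbitrary hypersurface (Proposition~\ref{local}). Here is the heuristic picture. An oscillation in the difference of two media acts as a small mirror. Near the boundary of the region where the media are known to agree, this mirror is visible if it reflects some first arrival into that region. When first arrivals come from all sides, every mirror is visible.

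Like \cite{BK,RS}, the proof uses a Carleman estimate. We work at complex wave numbers and put the travel time into the weight. Then no characteristic direction is tangent to the hypersurface, so convexity is not needed. The estimate serves only as a crude bound for the difference of the waves. The information about the coefficients comes from testing against approximate null solutions of the transposed operator. This device is taken from H\"ormander's work on non-solvability \cite[Chapter~VI]{H63}. At very high frequencies the test functions become Gaussian beams \cite{Ral}. A blow-up in phase space finishes the argument. For metrics we fix the gauge by using solutions as coordinates, in the spirit of \cite{LLS}.

Section~2 states the results, and Section~3 contains the proofs.

\section{Main results}

\subsection{Geometric setup}
We write $g(\xi,\eta)=g^{ab}\xi_a\eta_b$ for the bilinear form on complex covectors, and $g(\xi)=g(\xi,\xi)$. The dot product is also bilinear.

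\begin{definition}
The \emph{rays} of a point source $q$ are the unit speed geodesics $\gamma(t)$, $t>0$, starting from $q$. The rays of a direction $d$ are the geodesics of the form $\gamma(t)=z+td$, $z\perp d$, for $t\ll0$. The \emph{travel time} $T(x)$ is the least time at which a ray reaches $x$. The point $x$ is \emph{regular} for the source if only one ray reaches it at time $T(x)$, and $x$ is not a focal point on that ray.
\end{definition}

Thus $T$ is the distance from $q$ or, up to a constant, the distance from a remote hyperplane. The regular points form an open set, the complement of the cut locus. On this set $T$ is smooth and $g(dT)=1$.

\begin{definition}\label{ample}
A set of nonzero covectors at a point is \emph{determining} for type (I) if it is nonempty. It is determining for type (II) if no nonzero quadratic form vanishes on it. A finite set $\mathcal W$ of covectors is \emph{ample} if
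\[
\{\omega\in\mathcal W:\ \omega(X_0)>0,\ \omega(X_1)\ne0,\ \omega(X_2)\neq0\}
\]
is determining for all nonzero vectors $X_0,X_1,X_2$.
\end{definition}

For type (I) this says that $\mathcal W$ meets every open half-space, even after two hyperplanes are removed. Since the $X_i$ may be taken in a compact sphere, ampleness survives small perturbations of $\mathcal W$.

\begin{definition}
A finite set of sources \emph{illuminates} a point $x$ if the covectors $dT_j(x)$ of those sources for which $x$ is regular form an ample set. It illuminates the medium if it illuminates every point of $\overline\Omega$.
\end{definition}

The illuminated points form an open set. Different sources may be used at different points.

\subsection{Unique recovery results}

\begin{theorem}\label{indexThm}
Let $V,V'$ define media of type \textup{(I)}, with $V=V'$ outside $\Omega$. Suppose that a finite set of sources illuminates the first medium, and that $A_j=A_j'$ on $\mathbb S^{n-1}\times I$ for each of these sources. Then $V=V'$.
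\end{theorem}

\begin{theorem}\label{metricThm}
Let $g,g'$ define media of type \textup{(II)}, with $g=g'$ outside $\Omega$. Suppose that a finite set of sources illuminates the first medium, and that $A_j=A_j'$ on $\mathbb S^{n-1}\times I$ for each of these sources. Then $g=F^*g'$ for a diffeomorphism $F$ of $\R^n$ that is the identity outside $\Omega$.
\end{theorem}

The next theorem gives classes of media to which these results apply. Recall that a compact manifold is \emph{simple} if its boundary is strictly convex and the exponential map at each point is a diffeomorphism onto it.

\begin{theorem}\label{classThm}
\begin{enumerate}
\item[(a)] Let $\Omega_1\supset\overline\Omega$ be an open ball such that $(\overline{\Omega_1},g)$ is simple and contains all shortest paths between its points. Then every sufficiently dense finite set of point sources on $\partial\Omega_1$ illuminates the medium.
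\item[(b)] If every point of $\overline\Omega$ is regular for every direction, then every sufficiently dense finite set of directions illuminates the medium.
\item[(c)] Let the medium be of type \textup{(I)}, with $\supp V\subset\overline\Omega$ and
\[
\diam(\Omega)\,\norm{\nabla\log(1+V)}_\infty<2 .
\]
Then every dense set of directions has a finite subset that illuminates it.
\item[(d)] There are $5n-3$ directions and a number $\delta>0$ such that these directions illuminate every medium of type \textup{(I)} with $\supp V\subset\overline\Omega$ and $\norm{V}_{C^2}<\delta$.
\end{enumerate}
\end{theorem}

Every simple manifold occurs as $(\overline\Omega,g)$ in (a). Indeed, one extends it to a slightly larger simple ball and makes the metric very large in a surrounding shell. In all four cases the sources do not depend on the second medium, which is an arbitrary smooth medium of the same type with the same exterior.

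\section{Proofs}

We begin with the facts needed about the direct problem. Below, $\norm{\cdot}$ is the $L^2$ norm.

\begin{lemma}\label{direct}
Fix a medium and a source. The total field continues analytically from $k>0$ to $\Im k>0$, where $u(x,k)=\int e^{ikt}U(x,t)\,dt$ for a distribution $U$. Away from the point source, if there is one, the following hold.
\begin{enumerate}
\item[(a)] The wave front set of $U$ consists of the nonzero multiples of $(\xi(t),-1)$ over $(\gamma(t),t)$, where $\gamma$ is a ray and $\xi(t)$ is its unit covector. Moreover, $T(x)=\min\{t:(x,t)\in\supp U\}$.
\item[(b)] For $\Im k\ge1$, the function $u$ and its derivatives of order at most two are $O(|k|^Ce^{-T(x)\Im k})$, locally uniformly in $x$.
\item[(c)] Near a regular point there are $\delta>0$ and smooth functions $a_l$, with $a_0\ne0$, such that for every $m$ and $\Im k\geq1$,
\[
k^{-\nu}e^{-ikT}u=\sum_{l<m}a_lk^{-l}+O\big(|k|^{-m}+|k|^Ce^{-\delta\Im k}\big)\quad\text{in }C^2 .
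\]
Here $\nu=0$ for a direction and $\nu=(n-3)/2$ for a point.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are classical, and we recall their origin. Let $U$ solve $(\partial_t^2-L)U=0$ with $U=\delta(t-x\cdot d)$ for $t\ll0$, or let it be the forward solution of $(\partial_t^2-L)U=\delta(t)\delta_q$. The first assertion follows from the analytic continuation of the outgoing resolvent \cite{Vai}. Propagation of singularities \cite[Theorem~26.1.1]{H} gives the wave front set, and finite speed of propagation gives $\supp U\subset\{t\ge T(x)\}$. This proves (a).

By energy estimates and elliptic regularity, a sufficiently high time primitive of $U$ is locally $C^2$ and grows at most polynomially in $t$. It vanishes for $t<T(x)$, which gives (b).

Let $x_0$ be regular. For small $\delta$, the backward light cone of $(x_0,T(x_0)+3\delta)$ meets $\{t\geq T\}$ only near the unique minimizing ray, where $T$ is smooth. Hence the progressing wave expansion \cite[Chapter~VI]{CH}, \cite[Section~17.4]{H} is valid for $x$ near $x_0$ and $t<T(x)+2\delta$. Its terms are smooth multiples of $(t-T)_+^{l-\nu-1}/\Gamma(l-\nu)$, and its leading coefficient is nonzero. Taking the Fourier--Laplace transform, and estimating the part $t>T+\delta$ as in (b), gives (c).
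\end{proof}

Until the end of Proposition~\ref{local} we work in the following setting. A connected open set $N$ in the first medium is identified, by a diffeomorphism, with an open set in the second. Neither set contains a point source. There are coordinates on $N$ in which
\begin{equation}\label{gauge}
L'-L=h^{ab}\partial_a\partial_b,\qquad h^{ab}=g'^{ab}-g^{ab}.
\end{equation}
For type (I) we use the identity map and Cartesian coordinates, so that $h$ is a scalar matrix. Let $O\subset N$ be the largest open set on which $h=0$ and $u_j=u_j'$ for all $j$ and all $\Im k>0$.

Suppose that $\emptyset\ne O\ne N$. Then some ball in $O$ has a boundary point in $N\setminus O$. After an affine change of coordinates this point is the origin, and
\begin{equation}\label{touch}
g^{ab}(0)=g'^{ab}(0)=\delta^{ab},\qquad \{\rho>0\}\subset O,\qquad \rho=x_1-C_0|x|^2 .
\end{equation}
For type (I) the matrix $h$ is still scalar. The next four lemmas concern this situation. The first says that the second wave cannot arrive much earlier than the first.

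\begin{lemma}\label{front}
If $0$ is regular for a source in the first medium, then $T-T'=o(|\rho|)$ as $x\to0$.
\end{lemma}

\begin{proof}
We have $U=U'$ over $O$, so $T=T'$ on $\{\rho\geq0\}$ by Lemma~\ref{direct}(a) and continuity. Put $\omega=dT(0)$. Suppose that a ray of the second medium reaches $0$ at time $T'(0)$ with unit covector $\xi$. The first variation formula gives $T'(x)\le T'(0)+\xi\cdot x+o(|x|)$. Hence $(\xi-\omega)\cdot x\ge0$ whenever $x_1>0$, which means that $\xi=\omega+ce_1$ with $c\ge0$.

Suppose that $c>0$. Then $|\xi|=|\omega|$ gives $\xi_1=c/2>0$. The ray therefore continues into $\{\rho>0\}$, where it carries a singularity of $U'=U$. Near $(0,T(0))$ the wave front set of $U$ is conormal to $\{t=T(x)\}$. So the covector of the continued ray equals $dT$, and in the limit $\xi=\omega$, a contradiction.

Thus $\xi=\omega$. Wherever the Lipschitz function $T'$ is differentiable, $dT'$ is the covector of a minimizing ray. Limits of minimizing rays are minimizing, so $dT'(x)\to\omega$ as $x\to0$. Hence $T-T'$ has Lipschitz constant $o(1)$ on small balls about $0$. Since it vanishes on $\{\rho\ge0\}$, the claim follows.
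\end{proof}

For $\mu>0$ define
\[
\varphi=(\rho-|x|^2)+\tfrac\mu2(\rho-|x|^2)^2 .
\]
Then $d\varphi(0)=e_1$, and near the origin
\begin{equation}\label{weight}
\varphi\le-\tfrac12(|\rho|+|x|^2)\qquad\text{where }\rho\le0 .
\end{equation}
Fix a source for which $0$ is regular, and put $\omega=dT(0)$. For $\tau>0$ and $k\in\C$ let
\begin{gather*}
P=e^{\tau\varphi-ikT}(L'+k^2)e^{-\tau\varphi+ikT},\\
p(x,\xi;\tau,k)=g'(\xi+i\tau\,d\varphi+k\,dT)-k^2 .
\end{gather*}
The principal symbol of $P$, with $\tau$ and $k$ counted as parameters of order one, is $-p$. Given $B\ge1$, we call $(\tau,k)$ \emph{admissible} if
\[
0\le\Im k\le B\tau,\qquad\text{and either }\ |\Re k|\le B\tau\ \text{ or }\ \Im k\ge\tau/B .
\]
This condition is invariant under positive scaling. Our Poisson bracket is $\{f_1,f_2\}=\partial_\xi f_1\cdot\partial_xf_2-\partial_xf_1\cdot\partial_\xi f_2$.

\begin{lemma}\label{carleman}
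Assume that $\omega\cdot e_1\ne0$. For every sufficiently large $\mu$ there are $r,c,\tau_0>0$ such that the following holds for admissible $(\tau,k)$. If $|x|\le r$, $\xi\in\R^n$ and $p=0$, then
\begin{equation}\label{bracket}
|\partial_{\xi_1}p|\ge c(|\xi|+\tau),\qquad \{\Re p,\Im p\}\ge c\tau(|\xi|+\tau)^2 .
\end{equation}
Moreover, $\norm{W}\le\norm{PW}$ for $\tau\ge\tau_0$ and $W\in C_c^\infty(\{|x|<r\})$.
\end{lemma}

\begin{proof}
Write $k=\kappa+i\beta\tau$ and $\Phi=\varphi+\beta T$. Conjugation by $e^{i\kappa T}$ is unitary, and the corresponding shift of $\xi$ by $\kappa\,dT$ preserves Poisson brackets. After this shift, $p=p_1+2i\tau p_2$, where
\[
p_1=g'(\xi)-\tau^2g'(d\Phi)-\kappa^2+\beta^2\tau^2,\qquad p_2=g'(\xi,d\Phi)-\beta\kappa .
\]
Put $\Lambda^2=|\xi|^2+\kappa^2+\tau^2$. Consider the compact set of $(\xi,\kappa,\tau,\beta)$ such that $\Lambda=1$, $\tau\ge0$, $0\le\beta\le B$, and either $|\kappa|\le B\tau$ or $\beta\ge1/B$. We claim that on this set, at $x=0$,
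\begin{equation}\label{noglance}
p_1=p_2=0\quad\Longrightarrow\quad \zeta_1:=\xi_1+i\tau(1+\beta\omega_1)\ne0 .
\end{equation}

Suppose that $p_1=p_2=\zeta_1=0$. If $\tau>0$, then $1+\beta\omega_1=0$. If $\tau=0$, then $|\kappa|=|\xi|\neq0$, so $\beta\ge1/B$. In both cases $\beta>0$. Let $\tilde\omega=\omega-\omega_1e_1$, so that $|\tilde\omega|<1$. Now $p_2=0$ gives $\kappa=\xi\cdot\tilde\omega$, and therefore
\[
0=p_1=|\xi|^2-(\xi\cdot\tilde\omega)^2+\beta^2\tau^2(1-|\tilde\omega|^2).
\]
This forces $\Lambda=0$, and \eqref{noglance} is proved.

At $x=0$ we have $\partial_{\xi_1}p=2\zeta_1$ and
\[
\{p_1,p_2\}=2\mu|\zeta_1|^2+O(\Lambda^2),
\]
with the last term independent of $\mu$. For large $\mu$ the bracket is thus positive where $p_1=p_2=0$. By compactness, this and $\partial_{\xi_1}p\neq0$ persist for $|x|\le r$. Homogeneity gives \eqref{bracket}. It also gives, for some $C_1$,
\[
\{p_1,p_2\}+C_1(\Lambda^{-2}p_1^2+p_2^2)\ge c\Lambda^2 .
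\]

Let $P_1,P_2$ be symmetric differential operators with principal symbols $p_1,p_2$, and let $\Lambda$ also denote the Fourier multiplier. For large $\tau$,
\begin{align*}
\norm{(P_1+2i\tau P_2)W}^2&=\norm{P_1W}^2+4\tau^2\norm{P_2W}^2+2\tau(i[P_1,P_2]W,W)\\
&\ge2\tau\big(C_1\norm{\Lambda^{-1}P_1W}^2+C_1\norm{P_2W}^2+(i[P_1,P_2]W,W)\big)\\
&\ge c\tau\norm{\Lambda W}^2 .
\end{align*}
The last step is G{\aa}rding's inequality with the large parameter $|\kappa|+\tau$, as in \cite{LL}. The conjugated operator differs from $-(P_1+2i\tau P_2)$ by terms bounded by $C\norm{\Lambda W}$. These are absorbed for large $\tau$.
\end{proof}

Next we construct the test functions. Let $\xi_0\in\R^n$ and $\eps_0\ge0$, and suppose that $\eta_0=\xi_0+i\eps_0e_1$ satisfies $\eta_0\cdot\omega\ne0$. By the implicit function theorem, the equation
\begin{equation}\label{root}
g'(\eta+\sigma\,dT)=\sigma^2
\end{equation}
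has a solution $\sigma(x,\eta)$ near $(0,\eta_0)$, smooth in $x$ and holomorphic in $\eta$, with
\begin{equation}\label{root0}
\sigma(0,\eta)=-\frac{\eta\cdot\eta}{2\,\eta\cdot\omega}.
\end{equation}
When $\eps_0=0$, it is real for real $\eta$. For a parameter $\mathbf a=(x_*,\xi,\eps)$ near $\mathbf a_0=(0,\xi_0,\eps_0)$, put
\[
\sigma_{\mathbf a}=\sigma\big(x_*,\xi+i\eps\,d\varphi(x_*)\big),\qquad p_{\mathbf a}=p(\cdot,\cdot\,;\eps,\sigma_{\mathbf a}).
\]
Then $p_{\mathbf a}(x_*,\xi)=0$. We call $\mathbf a$ admissible if $\eps>0$ and $(\eps,\sigma_{\mathbf a})$ is admissible.

\begin{lemma}\label{beam}
In the situation of Lemma~\ref{carleman}, let $\mathbf a_0$ be a limit of admissible parameters. Then there are a phase $S(x,\mathbf a)$ and a finite sum $\alpha=\sum_{l\geq0}\lambda^{-l}\alpha_l(x,\mathbf a)$, smooth for $(x,\mathbf a)$ near $(0,\mathbf a_0)$, with the following properties.
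\begin{enumerate}
\item[(a)] At $x=x_*$ we have $S=0$, $dS=\xi$ and $\alpha_0=1$. The $\alpha_l$ are supported in a fixed ball about $0$, which may be taken arbitrarily small.
\item[(b)] If $\mathbf a$ is admissible, then $\Im S\le0$. If in addition $\lambda\ge1$, $\tau=\lambda\eps$ and $k=\lambda\sigma_{\mathbf a}$, then the transpose $P^t$ satisfies
\[
\norm{P^t(e^{-i\lambda S}\alpha)}\le C\lambda^{-n-2}+C\lambda^2e^{-c\tau}.
\]
\item[(c)] If $\eps_0>0$, the Hessian $S''(0,\mathbf a_0)$ has negative definite imaginary part.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{bracket} and continuity, $\partial_{\xi_1}p_{\mathbf a}\ne0$ at $(x_*,\xi)$. We first choose a real curve through $x_*$, transversal to $\{x_1=\text{const}\}$, and a complex symmetric matrix $Q$.

If $\eps_0>0$, take the line parallel to $e_1$. By \cite[Lemma~6.1.4]{H63}, if $v_1,v_2\in\C^n$ and $\Im(v_2\cdot\overline{v_1})>0$, then there is a symmetric matrix $Q$ with $\Im Q>0$ and $Qv_1=v_2$. Apply this with $v_1=\partial_\xi p_{\mathbf a_0}$ and $v_2=\partial_xp_{\mathbf a_0}$ at $(0,\xi_0)$. The required positivity is \eqref{bracket}.

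If $\eps_0=0$, take $Q=i\,\mathrm{Id}$. As the curve, take the projection of the bicharacteristic of the real symbol $p_{(x_*,\xi,0)}$ through $(x_*,\xi)$.

Let $s=x_1-x_{*1}$, and let $z\in\R^{n-1}$ be the displacement from the curve in the other coordinates. Near the base point, the equation $p_{\mathbf a}(x,dS)=0$ can be solved for $\partial_sS$. We seek $S$ as a polynomial of degree $m$ in $z$, with
\[
S=\xi\cdot(x-x_*)-\tfrac12Q(x-x_*)\cdot(x-x_*)\qquad\text{on }s=0 .
\]
Equating Taylor coefficients in $z$ up to degree $m$ gives a closed system of ordinary differential equations in $s$. Its solution is smooth in $\mathbf a$, and $p_{\mathbf a}(x,dS)=O(|z|^{m+1})$. In particular $dS(x_*)=\xi$, and
\begin{equation}\label{hess}
S''\partial_\xi p_{\mathbf a}+\partial_xp_{\mathbf a}=0\qquad\text{at }x_* .
\end{equation}

We claim that $\Theta=-\Im S$ satisfies
\begin{equation}\label{decay}
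\Theta\ge c(|z|^2+\eps s^2)
\end{equation}
in a fixed neighbourhood of $0$, for admissible $\mathbf a$ near $\mathbf a_0$. If $\eps_0>0$, then \eqref{hess} and the initial condition determine the Hessian. Hence $S''(0,\mathbf a_0)=-Q$, which gives both (c) and \eqref{decay}.

If $\eps_0=0$, write $\Theta=\Theta_0+\eps\Theta_1$, where $\Theta_0=\Theta|_{\eps=0}$. For $\eps=0$ the curve is a ray of a real symbol. Along it, the equations for $S$ and $dS$ are solved by the real bicharacteristic data, whatever the higher Taylor coefficients are. So $\Theta_0$ vanishes to second order on the curve, and the initial condition gives $\Theta_0\ge c|z|^2$. The smooth function $\Theta_1$ vanishes to second order at $x_*$, so
\[
\Theta_1=c_{\mathbf a}s^2+O(|s||z|+|z|^2+|s|^3).
\]
By \eqref{hess} and \eqref{bracket}, at $x_*$,
\[
\Theta''\partial_\xi p_{\mathbf a}\cdot\overline{\partial_\xi p_{\mathbf a}}=\{\Re p_{\mathbf a},\Im p_{\mathbf a}\}\ge c\eps .
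\]
Up to $O(\eps)$, the vector $\partial_\xi p_{\mathbf a}$ is tangent to the curve, and so lies in the kernel of $\Theta_0''$. The left side is therefore $2\eps c_{\mathbf a}|\partial_{\xi_1}p_{\mathbf a}|^2+O(\eps^2)$. Thus $c_{\mathbf a}$ is bounded below by a positive constant, and \eqref{decay} follows for small $\eps$.

Finally,
\[
e^{i\lambda S}P^t(e^{-i\lambda S}\alpha)=-\lambda^2p_{\mathbf a}(x,dS)\alpha+\lambda\mathcal D\alpha+(L')^t\alpha,
\]
where $\mathcal D$ is a first order operator with nonzero coefficient of $\partial_s$. Using polynomials in $z$ again, solve $\mathcal D\alpha_0=0$ and $\mathcal D\alpha_l=-(L')^t\alpha_{l-1}$, $1\le l\le m$, modulo $O(|z|^{m+1})$, with $\alpha_0=1$ on $s=0$. By \eqref{decay}, the error is $O(\lambda^{-n-2})$ when $m$ is large. Now multiply $\alpha$ by a fixed cutoff that equals one near $0$. For $\mathbf a$ near $\mathbf a_0$ this adds $O(\lambda^2e^{-c\lambda\eps})$, again by \eqref{decay}.
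\end{proof}

Take $r\le1$ so small that \eqref{weight} holds for $|x|\le r$. Let $\chi\in C_c^\infty(\{|x|<r\})$ equal one for $|x|\le r/2$, and put
\[
H_\tau=\chi e^{\tau\varphi}h .
\]
The next lemma extracts a nonzero profile from $H_\tau$. Its frequency $\lambda$ may be much larger than $\tau$, which is why Lemma~\ref{beam} includes the case $\eps_0=0$.

\begin{lemma}\label{profile}
Suppose that $0\in\supp h$. Then $\norm{H_\tau}=e^{o(\tau)}$. Along a sequence $\tau\to\infty$ there are $\lambda\ge\tau$, $x_*,\xi_*\in\R^n$ and $M\ge\lambda^{-n-1}\norm{H_\tau}$ such that
\[
\log\lambda=o(\tau),\qquad (x_*,\xi_*,\tau/\lambda)\to(0,\xi_0,\eps_0),\qquad 1\le|\xi_0|+\eps_0\le2,
\]
and the matrix-valued functions
\[
G_\tau(y)=M^{-1}\lambda^{-n/2}e^{-i\sqrt\lambda\,\xi_*\cdot y}H_\tau(x_*+y/\sqrt\lambda)
\]
converge in $\mathcal S'(\R^n)$ to a limit $G\ne0$.
\end{lemma}

\begin{proof}
By \eqref{weight}, $|H_\tau(x)|\le Ce^{-\tau|x|^2/2}$ and $\norm{\nabla H_\tau}\le C\tau$. Since $\varphi(0)=0$ and $0\in\supp h$, we have $\norm{H_\tau}=e^{o(\tau)}$. At least half of the integral of $|\widehat H_\tau|^2$ comes from the ball of radius $C\tau/\norm{H_\tau}=e^{o(\tau)}$.

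Cover this ball by the shells $\{\lambda\le\tau+|\zeta|<2\lambda\}$, where $\lambda=2^l\tau$ and $l\ge0$. One of them carries a fraction at least $2^{-l-2}\geq\lambda^{-1}$ of the integral. Fix this $\lambda$. Then $\log\lambda=o(\tau)$, and the shell contains a point $\zeta_0$ with $|\widehat H_\tau(\zeta_0)|\ge c\lambda^{-(n+1)/2}\norm{H_\tau}$.

Define
\[
\mathcal G(x,\zeta)=\int e^{-i\zeta\cdot x'-\lambda|x'-x|^2/2}H_\tau(x')\,dx' .
\]
We have $\int\mathcal G(x,\zeta_0)\,dx=(2\pi/\lambda)^{n/2}\widehat H_\tau(\zeta_0)$, and the region $|x|\ge2$ contributes $O(e^{-\lambda/4})\norm{H_\tau}$. Hence $\sup_x|\mathcal G(x,\zeta_0)|\ge\lambda^{-n-1}\norm{H_\tau}$ for large $\tau$. Let $(x_*,\lambda\xi_*)$ be a maximum point of
\[
|\mathcal G(x,\zeta)|\,\big(1+|\zeta-\zeta_0|/\sqrt\lambda\big)^{-4(n+1)},
\]
and put $M=|\mathcal G(x_*,\lambda\xi_*)|$. Then $M\ge\lambda^{-n-1}\norm{H_\tau}$. The bound $|\mathcal G|\le C\norm{H_\tau}$ gives $|\lambda\xi_*-\zeta_0|\le C\lambda^{3/4}$. The bound $|\mathcal G|\le Ce^{-\tau|x|^2/4}$ gives $x_*\to0$. So the stated limits hold along a subsequence.

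By maximality,
\[
\Big|\int e^{-i\theta\cdot y-|y-y'|^2/2}G_\tau(y)\,dy\Big|\le(1+|\theta|)^{4(n+1)}
\]
for all $y',\theta\in\R^n$, with equality at $y'=\theta=0$. The inversion formula for the windowed Fourier transform shows that $G_\tau$ is bounded in $\mathcal S'$. A further subsequence converges, and the equality case shows that the limit is nonzero.
\end{proof}

\begin{proposition}\label{local}
In the setting \eqref{gauge}, suppose that every point of $N$ is illuminated in the first medium. If $O\ne\emptyset$, then $O=N$.
\end{proposition}

\begin{proof}
Otherwise we may assume \eqref{touch} with $0\notin O$. If $h$ vanished in a ball about $0$, then each $u_j-u_j'$ would vanish there by elliptic unique continuation, and $0$ would belong to $O$. So $0\in\supp h$.

\emph{Step 1: the constants.} Put $\omega_j=dT_j(0)$ for the sources that are regular at $0$. By ampleness and compactness, there is $c_0\in(0,1]$ such that
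\[
\mathcal W(X_0,X_1)=\{\omega_j:\ \omega_j\cdot X_0\ge c_0|X_0|,\ |\omega_j\cdot X_1|\ge c_0|X_1|,\ |\omega_j\cdot e_1|\ge c_0\}
\]
is determining for all $X_0,X_1$. Let $B=5/c_0^2$. Choose $\mu$ and $r$ so that Lemma~\ref{carleman} applies to every regular source with $\omega_j\cdot e_1\ne0$. Decrease $r$ so that \eqref{weight} and Lemma~\ref{direct}(c) hold for $|x|\le r$. By Lemma~\ref{front} we may also assume that
\begin{equation}\label{late}
|T_j-T_j'|\le|\rho|/(2B)\qquad\text{for }|x|\leq r.
\end{equation}
Apply Lemma~\ref{profile}, and put $\eps=\tau/\lambda$ and $\eta_0=\xi_0+i\eps_0e_1$.

\emph{Step 2: the wave numbers.} We shall choose a vector $Y\ne0$ and work with an arbitrary $\omega\in\mathcal W(Y,\xi_0)$. Any such $\omega$ satisfies $|\eta_0\cdot\omega|\ge c_0|\eta_0|$, so the root $\sigma$ of \eqref{root} is defined. For $\theta\in\R^n$ put
\[
\mathbf a(\theta)=(x_*,\ \xi_*+\theta/\sqrt\lambda,\ \eps),\qquad k=k(\theta)=\lambda\sigma_{\mathbf a(\theta)} .
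\]
We claim that there is a nonempty open set $\Xi\subset\R^n$, equal to $\R^n$ if $\eps_0=0$, with the following property. For large $\tau$, locally uniformly in $\theta\in\Xi$,
\begin{equation}\label{goodk}
(\tau,k)\text{ is admissible},\qquad c\sqrt\lambda\le|k|\le C\lambda,\qquad \frac{\Im k}{\log\lambda}\to\infty .
\end{equation}

Suppose first that $\eta_0\cdot\eta_0\ne0$. Take $\Xi=\R^n$ and
\[
Y=(|\xi_0|^2-\eps_0^2)e_1-2(\xi_0\cdot e_1)\xi_0,\qquad\text{so that}\quad |Y|=|\eta_0\cdot\eta_0| .
\]
By \eqref{root0},
\[
\frac k\lambda\to\sigma_0=-\frac{\eta_0\cdot\eta_0}{2\,\eta_0\cdot\omega},\qquad
\frac{\Im k}\tau\to\beta_0=\frac{Y\cdot\omega}{2|\eta_0\cdot\omega|^2}.
\]
When $\eps_0=0$, the second limit uses that $\sigma$ is real for real $\eta$, so that $\Im\sigma_{\mathbf a}/\eps$ is smooth in $\mathbf a$. We have $0<|\sigma_0|\le1/c_0$ and $0<\beta_0\le1/(2c_0^2)<B$. If $\eps_0\ge1/4$, then $|\sigma_0|/\eps_0<B$. If $\eps_0<1/4$, then $|\xi_0|\ge3\eps_0$, so $|Y|\ge\frac45|\eta_0|^2$ and $\beta_0\ge2c_0/5>1/B$. Since $\log\lambda=o(\tau)$, this proves \eqref{goodk}.

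Suppose next that $\eta_0\cdot\eta_0=0$. Then $\xi_0\perp e_1$ and $\eps_0=|\xi_0|\ge1/2$, and $k=o(\tau)$. Let $\vartheta_\tau=g'(\xi_*+i\eps\,d\varphi)$, evaluated at $x_*$. This number does not depend on the source. Passing to a subsequence, we may write $\vartheta_\tau=|\vartheta_\tau|(\vartheta+o(1))$ with $|\vartheta|=1$. Take
\[
Y=-\Im(\vartheta\,\overline{\eta_0}),\qquad \Xi=\Big\{\theta:\ \Im\frac{\eta_0\cdot\theta}{\eta_0\cdot\omega}<0\Big\}.
\]
Since $\Re\eta_0$ and $\Im\eta_0$ are linearly independent, $Y\ne0$ and $\Xi$ is a half-space. By \eqref{root} and \eqref{root0},
\[
\sigma_{\mathbf a(\theta)}=-|\vartheta_\tau|\Big(\frac{\vartheta}{2\,\eta_0\cdot\omega}+o(1)\Big)-\frac1{\sqrt\lambda}\Big(\frac{\eta_0\cdot\theta}{\eta_0\cdot\omega}+o(1)\Big).
\]
The first term has nonnegative imaginary part because $Y\cdot\omega>0$. Thus $\Im k\ge c\sqrt\lambda$, and \eqref{goodk} holds again.

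\emph{Step 3: an orthogonality relation.} Fix $\omega\in\mathcal W(Y,\xi_0)$ and its source, and let $\theta$ range over a compact subset of $\Xi$. By \eqref{gauge}, $(L'+k^2)(u-u')=h^{ab}\partial_a\partial_bu$. Set
\[
W=k^{-\nu-2}\chi e^{\tau\varphi-ikT}(u-u').
\]
Lemma~\ref{direct}(c) and \eqref{goodk} give
\[
k^{-\nu-2}e^{-ikT}\partial_a\partial_bu=m_{ab}(x,k)+O(\lambda^{-n-2}).
\]
Here $m_{ab}$ is a polynomial in $1/k$ with smooth coefficients, and its constant term is $-a_0\,\partial_aT\,\partial_bT$.

The function $[L',\chi](u-u')$ is supported where $|x|\ge r/2$ and $\rho\le0$. There, by \eqref{weight} and \eqref{late},
\[
\tau\varphi+|T-T'|\,\Im k\le-\tau r^2/8 .
\]
By Lemma~\ref{direct}(b), its contribution to $PW$ is $O(\lambda^Ce^{-\tau r^2/8})$. Both $\lambda$ and $\norm{H_\tau}$ are $e^{o(\tau)}$, so
\[
PW=H_\tau^{ab}m_{ab}+O\big(\lambda^{-n-2}\norm{H_\tau}\big)\qquad\text{in }L^2 .
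\]
Lemma~\ref{carleman} now gives $\norm W\le C\norm{H_\tau}$. Let $v_\theta=e^{-i\lambda S}\alpha$ be the bounded function of Lemma~\ref{beam} with parameter $\mathbf a(\theta)$. From $\int(PW)v_\theta=\int W\,P^tv_\theta$ we obtain
\begin{equation}\label{orth}
\int H_\tau^{ab}m_{ab}\,v_\theta\,dx=O\big(\lambda^{-n-2}\norm{H_\tau}\big)=O(M/\lambda).
\end{equation}

\emph{Step 4: passage to the limit.} Write $S(x,\mathbf a)=\xi\cdot(x-x_*)+R(x,\mathbf a)$, so that $R$ vanishes to second order at $x_*$. For $\psi\in C_c^\infty(\Xi)$ and $x=x_*+y/\sqrt\lambda$, define
\[
\Psi_{\tau,ab}(y)=\int\psi(\theta)\,e^{-i\theta\cdot y-i\lambda R(x,\mathbf a(\theta))}\,\alpha\,m_{ab}\,d\theta .
\]
Then \eqref{orth} says that $\langle G_\tau^{ab},\Psi_{\tau,ab}\rangle\to0$.

We check that $\Psi_\tau$ is bounded in $\mathcal S(\R^n)$. On its support $|y|\le r_1\sqrt\lambda$, where $r_1$ is as small as we like by Lemma~\ref{beam}(a). Every $\theta$-derivative of $\lambda R$ of positive order is $O(|y|^2/\sqrt\lambda)=O(r_1|y|)$. So the $\theta$-gradient of the phase has length at least $|y|/2$. The exponential has modulus at most one. All derivatives of $\alpha\,m_{ab}$ in $(y,\theta)$ are bounded, because $|k|\ge c\sqrt\lambda$ and the $\theta$-derivatives of $k$ are $O(\sqrt\lambda)$. Repeated integration by parts in $\theta$ gives rapid decay in $y$, uniformly in $\tau$. Derivatives in $y$ only add factors which, together with their $\theta$-derivatives, are bounded by powers of $1+|y|$. This proves the boundedness.

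Put $E(y)=\exp\big(-\frac i2S''(0,\mathbf a_0)y\cdot y\big)$. Pointwise, and hence in $\mathcal S$,
\[
\Psi_{\tau,ab}\to-a_0(0)\,\omega_a\omega_b\,E\,\widehat\psi .
\]
Therefore the Fourier transform of the tempered distribution $E\,G^{ab}\omega_a\omega_b$ vanishes on $\Xi$. If $\eps_0=0$, then $\Xi=\R^n$. If $\eps_0>0$, then $E$ is a decaying Gaussian by Lemma~\ref{beam}(c), and this Fourier transform is entire. In both cases $G^{ab}\omega_a\omega_b=0$.

This holds for every $\omega$ in the determining set $\mathcal W(Y,\xi_0)$. Since $G$ is symmetric, and scalar for type (I), we get $G=0$. This contradicts Lemma~\ref{profile}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{indexThm}]
Rellich's lemma and unique continuation give $u_j=u_j'$ outside $\overline\Omega$ for $k\in I$. By analyticity the same holds for $\Im k>0$. Let $N\supset\overline\Omega$ be a slightly larger open ball that is illuminated and contains no point source. Then \eqref{gauge} holds, and $O\supset N\setminus\overline\Omega$. Proposition~\ref{local} gives $V=V'$ in $N$.
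\end{proof}

\begin{proof}[Proof of Theorem~\ref{metricThm}]
As above, $u_j=u_j'$ outside $\overline\Omega$, and we choose $N$ in the same way. Call a germ of a diffeomorphism $F$ at a point of $N$ \emph{matching} if $F^*g'=g$ and $u_j'\circ F=u_j$ for all $j$ and $k$. The identity is matching on $N\setminus\overline\Omega$. Two local isometries on a connected open set agree if they agree near one point. So the continuation of a matching germ along a path is unique. We show that it always exists.

Let $x(t)$, $0\le t\le1$, be a smooth path in $N$, and let $F_t$, $t<1$, be a continuation by matching germs. The path $F_t(x(t))$ has finite length, so it tends to a point $x_0'$. This point is not a point source, because the $u_j$ are bounded along $x(t)$. Put $x_0=x(1)$.

An ample set spans the cotangent space. So there are $n$ sources, say $a=1,\dots,n$, that are regular at $x_0$ and have independent $dT_a(x_0)$. Fix a large $\kappa>0$. By Lemma~\ref{direct}(c), the real functions $y^a=u_a(\cdot,i\kappa)$ are coordinates near $x_0$. Put $y'^a=u_a'(\cdot,i\kappa)$. Letting $t\to1$ gives
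\[
y'(x_0')=y(x_0),\qquad g'(dy'^a,dy'^b)(x_0')=g(dy^a,dy^b)(x_0).
\]
Hence the $y'^a$ are coordinates near $x_0'$. The map $\tilde F=(y')^{-1}\circ y$ is defined near $x_0$, and its germ at $x(t)$ is $F_t$ for $t$ near $1$. In these coordinates
\[
\Delta_g=g^{ab}\partial_a\partial_b+\kappa^2y^a\partial_a,\qquad
\Delta_{g'}=g'^{ab}\partial_a\partial_b+\kappa^2y^a\partial_a ,
\]
since the first order coefficients are the Laplacians of the coordinate functions. Thus \eqref{gauge} holds on a coordinate ball about $x_0$, with $O\neq\emptyset$. By Proposition~\ref{local}, $\tilde F$ is matching on this ball. This continues the germ to $t=1$.

Since $N$ is simply connected, the continuations of one identity germ define a local isometry $F:(N,g)\to(\R^n,g')$. It is the identity on the connected set $N\setminus\overline\Omega$, so it extends by the identity to all of $\R^n$. A local isometry between complete connected manifolds is a covering map. Hence $F$ is a diffeomorphism.
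\end{proof}

\begin{proof}[Proof of Theorem~\ref{classThm}]
Every nonempty open subset of the unit sphere contains a finite determining set. By compactness in $(X_0,X_1,X_2)$, a finite ample set exists. Since ampleness is stable, every sufficiently dense finite subset of the sphere is ample.

(a) and (b). In both cases every $x\in\overline\Omega$ is regular for every source in the family. The covector $dT(x)$ is jointly continuous in $x$ and the source, because the minimizing ray is unique. It suffices to show that, for each $x$, it takes all unit values. In (a) this follows by tracing a geodesic backwards from $x$ to $\partial\Omega_1$. In (b) the covector determines the ray and hence the incident direction. So we have a continuous injection between spheres of the same dimension, and such a map is onto.

(c) Geodesics have Euclidean curvature at most $K=\frac12\norm{\nabla\log(1+V)}_\infty$. After Euclidean length $s\le\pi/(2K)$, a geodesic has turned by at most $Ks$. It has also advanced at least $K^{-1}\sin Ks$ in its initial direction. As $K\diam\Omega<1$, every geodesic leaves $\overline\Omega$ for good, and turns by at most $\arcsin(K\diam\Omega)<\pi/2$.

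Fix $x\in\overline\Omega$. Let $\mathcal E$ be the smooth map that sends a unit covector at $x$ to the incoming direction of its geodesic. Then $x$ is a focal point on that ray exactly when the differential of $\mathcal E$ is singular. By Sard's theorem, the regular values of $\mathcal E$ form an open dense set. Near a regular value there are finitely many smooth branches of rays through $x$, with arrival times $t_i(d)$.

Suppose that the $i$th ray is $z_i+td$ for $t\ll0$. By the first variation formula, the spherical gradient of $t_i$ is $z_i$. These vectors are distinct, so ties between the $t_i$ are nowhere dense. Hence $x$ is regular for an open dense set of directions, and on this set $dT(x)$ is a locally invertible smooth function of the direction.

Given $X_0,X_1,X_2$, we can therefore choose a direction from the prescribed dense set, close to $X_0/|X_0|$, for which $x$ is regular and $dT(x)$ annihilates neither $X_1$ nor $X_2$. The bound on the turning angle gives $dT(x)(X_0)>0$. These conditions are open in $(x,X_0,X_1,X_2)$. By compactness, finitely many directions suffice.

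(d) Normalize the vectors $(-1)^j(1,j,\dots,j^{n-1})$, $1\le j\le2m+n-1$. Any $n$ of them are independent, and by Gale's lemma \cite[Lemma~3.5.1]{Mat} every open half-space through the origin contains at least $m$ of them. Two hyperplanes contain at most $2n-2$ of them. So for $m=2n-1$ we obtain an ample set of $5n-3$ directions for type (I).

If $V$ is small in $C^2$, the map $(z,t)\mapsto\gamma(t)$ is $C^1$-close to $z+td$ for bounded $t$. It is then injective and nonsingular there. So every point of $\overline\Omega$ is regular, and $dT$ is close to the incident direction. The claim follows from the stability of ampleness.
\end{proof}

\end{document}
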